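\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{\textbf{Order by disorder in the quantum $J_1$--$J_2$ antiferromagnet}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the frustrated Heisenberg model on the square lattice, with
$0<|J_1|<2J_2$ and fixed large spin, has the Ising long range order predicted by
Chandra, Coleman and Larkin. The result holds in the thermodynamic limit, both in the
ground state and at low positive temperature.
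\end{abstract}

\section{Introduction}

Fournais \cite{F}, building on \cite{BFS}, obtains Bose--Einstein condensation on long
length scales as follows. One localizes to small boxes while holding back a part of the
kinetic energy, and bounds the energy in each box by Bogoliubov's method. The part held
back then converts the precision of this bound into order. (See \cite{J} for a recent
development.) Here we apply this idea to a frustrated quantum magnet. The order
parameter is discrete, and this will let us go on to the thermodynamic limit.

The problem is that of \emph{order by disorder} \cite{V,Sh,H}. In the $J_1$--$J_2$ model
with $|J_1|<2J_2$, a classical ground state consists of two N\'eel ordered sublattices
at an arbitrary angle. The zero point energy of the spin waves is lowest when the two
are parallel or antiparallel. Chandra, Coleman and Larkin \cite{CCL} predicted in 1990
that this choice of sign is an Ising variable which orders at positive temperature,
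although the Mermin--Wagner theorem excludes magnetic order there. There is numerical
support for the prediction \cite{W,GM}. As far as we know it has not been proved for any
finite spin, at any temperature.

The closest rigorous results are the following. Biskup, Chayes and Kivelson \cite{BCK}
proved the prediction for classical two-component spins. Biskup, Chayes and Starr
\cite{BCS} transferred classical results of this type to certain quantum models of large
spin $S$, at temperatures $T\gg S^{3/2}$, where the selection is thermal. Both papers use
reflection positivity, which is not known to hold for our model. Selection by quantum
fluctuations has been established for finitely many large spins \cite{D}, and for small
quantum perturbations of discrete classical models \cite{DFFR,KU}. Spin wave asymptotics
of the free energy are known for the ferromagnet \cite{CGS,K}. In the present problem the
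classical degeneracy is continuous, the spin waves are gapless, and the symmetry to be
broken does not act site by site.

To state the result, let $\bS_x$, $x\in\Z^2$, be spin operators with
$\bS_x^2=S(S+1)$, and let
\begin{equation}
H=J_1\sum_{|x-y|=1}\bS_x\cdot\bS_y+J_2\sum_{|x-y|=\sqrt2}\bS_x\cdot\bS_y ,
\end{equation}
each pair being counted once. We label the corners of a plaquette $P$ by $1,2,3,4$,
counterclockwise from the lower left. The order parameter is
\begin{equation}
\sigma_P:=\frac1{4S^2}(\bS_1-\bS_3)\cdot(\bS_2-\bS_4).
\end{equation}
It is invariant under spin rotations. It is odd under the reflection
$x_1\leftrightarrow x_2$, which is a symmetry of $H$. Its classical value is $\pm1$ in
the striped configurations
\begin{equation}
\Omega^+_x:=(-1)^{x_2}e,\qquad \Omega^-_x:=(-1)^{x_1}e,
\end{equation}
where $e\in\mathbb R^3$ is a fixed unit vector.

Let $f(T,\lambda)$ be the free energy per site of $H-\lambda\sum_P\sigma_P$ in the
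thermodynamic limit. For $T=0$ it is the ground state energy per site. It does not depend
on boundary conditions. An \emph{equilibrium state} is a translation invariant state
minimizing the free energy density. Such a state is a KMS state if $T>0$ and a ground
state if $T=0$ \cite[Section 6.2]{BR}.

\begin{assumption}\label{ass}
The couplings satisfy $0<|J_1|<2J_2$.
\end{assumption}

\begin{thm}\label{thm:main}
Let Assumption~\ref{ass} hold and let $\epsilon>0$. There are $S_0,c_0>0$, depending only
on $J_1/J_2$ and $\epsilon$, such that the following holds for all $S\ge S_0$ and
$0\le T\le c_0J_2S/\log S$.
\begin{enumerate}
\item[(i)] For all real $\lambda$,
\begin{equation}\label{eq:kink}
f(T,\lambda)\le f(T,0)-(1-\epsilon)|\lambda| .
\end{equation}
Moreover, $H$ has two $SU(2)$ invariant equilibrium states $\omega^\pm$ with
$\pm\omega^\pm(\sigma_P)\ge1-\epsilon$.
\item[(ii)] There is an even integer $\ell$, independent of $T$, such that on every torus
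of side $L=R\ell$, with $R\ge100$ an integer,
\begin{equation}\label{eq:lro}
\Big\langle\Big(L^{-2}\sum_P\sigma_P\Big)^2\Big\rangle\ge1-\epsilon .
\end{equation}
Here $\langle\cdot\rangle$ is the Gibbs state of $H$ if $T>0$, and any ground state if
$T=0$.
\end{enumerate}
\end{thm}

\begin{rem}
At high temperature the equilibrium state is unique \cite{BR}, so $\sigma_P$ has
expectation zero. Theorem~\ref{thm:main} therefore gives a phase transition at positive
temperature. At $T=0$, \eqref{eq:lro} says that quantum fluctuations alone select the
collinear states: among classical ground states $\sigma_P$ takes every value in $[-1,1]$.
\end{rem}

\begin{rem}
Twisting the spins over a length $\ell$ costs an energy $S^2\ell^{-2}$ per site, and the
zero point energy is of order $S$. So $\sqrt S$ takes the place of the Gross--Pitaevskii
length in \cite{F}. In Section~\ref{sec:box} we find the zero point energy of a small box
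while retaining the twisting energy. In Section~\ref{sec:loc} this gives order on blocks
much larger than $\sqrt S$. The localization is done by measuring the spins on a sparse
grid in coherent states \cite{L}.

Measuring everywhere would cause an error proportional to the volume, and so limit the
length scale as in \cite{F}. In Section~\ref{sec:order} we measure only along the contour
through one given block. The error is then proportional to the length of that contour.
This bounds the expected length, which is enough to conclude. The use of coarse grained
contours is familiar from Kac models \cite{P}, and the induction on their size from
Pirogov--Sinai theory \cite{Z}. No cluster expansion is needed.
\end{rem}

\begin{rem}
The proof gives no useful value of $S_0$ and says nothing about small spins. The range of
temperatures should not be optimal, since one expects the transition at $T$ of order
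$J_2S^2$. We make no claim about magnetic order in the ground state.
\end{rem}

\section{Energy in small boxes}\label{sec:box}

We choose units with $J_2=2$ and put $g:=J_1/(2J_2)$. Positive constants $c,C$ depend only
on $g$. Dependence on the box size $r$ is shown by writing $C_r$ or $O_r$. Up to a
constant, $H=\sum_Ph_P$ with
\begin{equation}
h_P:=(\bS_1+\bS_3)^2+(\bS_2+\bS_4)^2+2g\,(\bS_1+\bS_3)\cdot(\bS_2+\bS_4).
\end{equation}
A \emph{configuration} is a family of vectors $m_x\in\mathbb R^3$ with $|m_x|\le1$. We
write $h_P(m)$ for $h_P$ with $\bS_x$ replaced by $m_x$, and we define
\begin{align}
D_P(m)&:=|m_1+m_3|^2+|m_2+m_4|^2,&
\sigma_P(m)&:=\tfrac14(m_1-m_3)\cdot(m_2-m_4),\\
G_P(m)&:=S^2D_P(m)+S(1-|\sigma_P(m)|),&
G^\pm_P(m)&:=S^2D_P(m)+S(1\mp\sigma_P(m)).
\end{align}
Then $|\sigma_P(m)|\le1$ and $(1-|g|)D_P(m)\le h_P(m)\le2D_P(m)$. A region in place of the
subscript $P$ denotes the sum over the plaquettes in that region.

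A site is even or odd according to the parity of $x_1+x_2$. The \emph{classical ground
states} are given by $\bar m_x=(-1)^{x_2}n$ on even sites and $\bar m_x=(-1)^{x_2}n'$ on
odd sites, with unit vectors $n,n'$. For these, $\sigma_P(\bar m)=n\cdot n'=:\bar\sigma$.

Let $r\ge4$ be even. A \emph{box} $K$ is a translate of $[0,r]^2$ by a vector in $r\Z^2$.
Its sites are divided into the boundary $\partial K$ and the interior $K^\circ$. Suppose
that $m$ has unit length on $\partial K$. Let $\bar m$ be the classical ground state which
agrees with $m$ at the lower left corner of $K$ and at its right neighbour. Sites of
equal parity are joined by diagonals of plaquettes in $K$, so
\begin{equation}\label{eq:rigid}
\max_{x\in K}|m_x-\bar m_x|\le C_rD_K(m)^{1/2}.
\end{equation}

A state is \emph{pinned} at $x$ to the unit vector $\Omega$ if the spin at $x$ is in the
coherent state $|\Omega\rangle$ (see Appendix~\ref{app}). This spin is then uncorrelated
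with all others. We write $H_K:=\sum_{P\subset K}h_P$.

\begin{thm}\label{thm:box}
Let $S$ be sufficiently large, depending on $r$ and $g$. There is a number $E_0$, with
$0\le E_0\le CSr^2$, such that the following holds.
\begin{enumerate}
\item[(a)] If $\rho$ is a state pinned on $\partial K$, and $m_x:=\rho(\bS_x)/S$, then
\begin{equation}
\rho(H_K)\ge E_0+c\,G_K(m)-S .
\end{equation}
\item[(b)] If $m$ is a configuration of unit vectors on $K$, there is a state $\rho$,
pinned to $m$ on $\partial K$, with
\begin{equation}
\rho(H_K)\le E_0+C\,G_K(m)+S .
\end{equation}
\end{enumerate}
\end{thm}

It is important for later that $c$ and $C$ do not depend on $r$.

\begin{proof}[Proof of Theorem~\ref{thm:box}]
Let $2A_1$ and $2A_2$ be the adjacency matrices of the horizontal and of the vertical
bonds in $K^\circ$. The matrices $A_1,A_2$ commute, and their joint eigenvalues are
$c_i=\cos(\pi j_i/r)$ with $1\le j_1,j_2\le r-1$. For $|\sigma|\le1$ define
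\begin{equation}
Q:=4\big(1+A_1A_2+g(A_1+A_2)\big),\qquad
Q_\sigma:=4\big(1-A_1A_2+g\sigma(A_1-A_2)\big).
\end{equation}
Both are positive definite, because $|c_1\pm c_2|\le1\pm c_1c_2$. For a classical ground
state we have $(Q_{\bar\sigma})_{xy}=Q_{xy}\,\bar m_x\cdot\bar m_y$.

Let $\rho$ be pinned on $\partial K$, with $\rho(\bS_x)=Sm_x$, and put
$\xi_x:=\bS_x-Sm_x$. A pinned spin has $\rho(\xi_x^2)=S$. Expanding $H_K$ gives
\begin{equation}\label{eq:split}
\rho(H_K)=S^2h_K(m)+(8r-4)S+\sum_{x,y\in K^\circ}Q_{xy}\,\rho(\xi_x\cdot\xi_y).
\end{equation}
The first term is the twisting energy that we retain. The last term will produce the zero
point energy $S\varepsilon(\bar\sigma)$, where
\begin{equation}
\varepsilon(\sigma):=\tr(QQ_\sigma)^{1/2}\in[0,Cr^2].
\end{equation}
We set $E_0:=S(8r-4+\varepsilon(1))$.

\begin{lem}[Selection]\label{lem:sel}
For $|\sigma|\le1$,
\begin{equation}
cr^2(1-|\sigma|)\le\varepsilon(\sigma)-\varepsilon(1)\le Cr^2(1-|\sigma|).
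\end{equation}
\end{lem}

\begin{proof}
We have
\[
\varepsilon(\sigma)=4\sum_{j_1,j_2}\sqrt{1+c_1c_2+g(c_1+c_2)}\;
\sqrt{1-c_1c_2+g\sigma(c_1-c_2)} .
\]
Exchanging $j_1$ and $j_2$ shows that $\varepsilon$ is even. From
$|c_1-c_2|\le1-c_1c_2$ we get $|\varepsilon'|\le Cr^2$, and hence the upper bound. Also
\[
-\varepsilon''\ge c\,g^2\sum_{j_1,j_2}\sqrt{1+c_1c_2}\,(c_1-c_2)^2\ge cr^2 .
\]
Since $\varepsilon(1)=\varepsilon(-1)$, this implies
$\varepsilon(\sigma)-\varepsilon(1)\ge cr^2(1-\sigma^2)$.
\end{proof}

The next lemma is Bogoliubov's completion of the square, written in the form of
Robertson's uncertainty relation \cite{Ro}. Let $J(m)$ be the matrix with entries
$\delta_{xy}\sum_c\epsilon_{abc}m_x^c$ on $\ell^2(K^\circ)\otimes\mathbb C^3$. We let $Q$
act on the first factor, and $\|\cdot\|_1$ is the trace norm.

\begin{lem}[Zero point energy]\label{lem:bog}
The last term in \eqref{eq:split} is at least $S\Theta(m)$, where
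\[
\Theta(m):=\tfrac12\|Q^{1/2}J(m)Q^{1/2}\|_1 .
\]
For a classical ground state, $\Theta(\bar m)=\varepsilon(\bar\sigma)$.
\end{lem}

\begin{proof}
By the commutation relations, the matrix $\rho(\xi_x^a\xi_y^b)$ equals
$M+\frac i2SJ(m)$ with $M$ real and symmetric. It is non-negative, since
$\rho(A^*A)\ge0$ for every linear combination $A$ of the $\xi_x^a$. So is its complex
conjugate. Therefore
\[
Q^{1/2}MQ^{1/2}\ge\pm\tfrac i2S\,Q^{1/2}J(m)Q^{1/2}.
\]
The first claim follows by computing $\tr(QM)$ in an eigenbasis of the right side.

Choose a unit vector $\nu$ orthogonal to $n$ and $n'$, and put
$\tau_x:=\bar m_x\times\nu$. Define $(U\varphi)_x:=\varphi_x\nu$ and
$(U'\varphi)_x:=\varphi_x\tau_x$. Then $J(\bar m)=UU'^*-U'U^*$. The maps $Q^{1/2}U$ and
$Q^{1/2}U'$ have orthogonal ranges, and $U^*QU=Q$, $U'^*QU'=Q_{\bar\sigma}$. So the
non-zero singular values of $Q^{1/2}J(\bar m)Q^{1/2}$ are the eigenvalues of
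$(QQ_{\bar\sigma})^{1/2}$, each taken twice.
\end{proof}

We now prove (a). Suppose first that $D_K(m)\ge Ar^2/S$, with $A$ large depending on $g$.
Drop the last term of \eqref{eq:split}. Half of $S^2h_K(m)$ exceeds $S\varepsilon(1)$, and
the other half exceeds $cG_K(m)$. If instead $D_K(m)<Ar^2/S$, then
$m-\bar m=O_r(S^{-1/2})$ by \eqref{eq:rigid}. Since $\Theta$ is Lipschitz, the two lemmas
give
\[
S\Theta(m)\ge S\varepsilon(\bar\sigma)-C_r\sqrt S
\ge S\varepsilon(1)+cS\sum_{P\subset K}(1-|\sigma_P(m)|)-C_r\sqrt S .
\]
Together with \eqref{eq:split} this proves (a).

For (b), if $D_K(m)\ge r^2/S$ we take the product of the coherent states $|m_x\rangle$.
The last term of \eqref{eq:split} is then $4S(r-1)^2\le4S^2D_K(m)$, which suffices.

Otherwise $m-\bar m=O_r(S^{-1/2})$. Consider harmonic oscillators on $K^\circ$, with
$[q_x,p_y]=i\delta_{xy}$ and Hamiltonian $q\cdot Qq+p\cdot Q_{\bar\sigma}p$. The ground
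state is an even Gaussian of energy $\varepsilon(\bar\sigma)$. Project it onto total
occupation number at most $n_0$ and normalize. For $n_0$ large, the resulting vector
$\psi$ has energy at most $\varepsilon(\bar\sigma)+\frac12$. By compactness, $n_0$ can be
chosen independently of $\bar\sigma\in[-1,1]$.

Let $(\nu'_x,\tau'_x,m_x)$ be an oriented orthonormal frame within $O_r(S^{-1/2})$ of
$(\nu,\tau_x,\bar m_x)$. For $2S>n_0$ we regard $\psi$ as a state of the interior spins
through the Holstein--Primakoff formulas
\[
m_x\cdot\bS_x=S-a_x^*a_x,\qquad
(\nu'_x+i\tau'_x)\cdot\bS_x=(2S-a_x^*a_x)^{1/2}a_x,\qquad
a_x=\frac{q_x+ip_x}{\sqrt2}.
\]
Since $\psi$ is even, its mean spins are $Sm_x+O_r(1)$. As $S^2h_K(m)=O_r(S)$, the first
term of \eqref{eq:split} for this state is $S^2h_K(m)+O_r(\sqrt S)$. Furthermore,
$\xi_x\psi=\sqrt S(q_x\nu+p_x\tau_x)\psi+O_r(1)$. So the last term is at most
$S\varepsilon(\bar\sigma)+\frac12S+O_r(\sqrt S)$. The upper bound in
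Lemma~\ref{lem:sel} now gives (b).
\end{proof}

\section{Localization to small boxes}\label{sec:loc}

We fix a large even integer $t$, depending on $g$ and $\epsilon$, and then take $S$ large
depending on $t$. The remaining parameters satisfy
\begin{equation}\label{eq:par}
r=t^7,\qquad \ell\in r\mathbb N,\qquad t^2\sqrt S\le\ell\le2t^2\sqrt S,\qquad
0\le T\log(2S+1)\le t^{-7}S .
\end{equation}
The \emph{grid} is the union of the boundaries of all boxes. A \emph{block} is a translate
of $[0,\ell]^2$ by a vector in $\ell\Z^2$. Two blocks \emph{touch} if they have a point in
common, and connectedness of sets of blocks refers to this relation. For a set $\Lambda$
of blocks, $|\Lambda|$ is their number, and $\partial\Lambda$ consists of the blocks in
$\Lambda$ that touch a block outside $\Lambda$.

For a state $\rho$ on the sites of $\Lambda$ define
\begin{equation}
\cF_\Lambda(\rho):=\sum_{K\subset\Lambda}\big(\rho(H_K)-E_0\big)-T\cS_\Lambda(\rho).
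\end{equation}
Here $\cS_\Lambda$ is the entropy of the restriction to the union of the corresponding
translates of $[0,\ell)^2$, so that each site is assigned to one block. For disjoint sets
of blocks, subadditivity of the entropy gives
\begin{equation}\label{eq:super}
\cF_{\Lambda\cup\Lambda'}(\rho)\ge\cF_\Lambda(\rho)+\cF_{\Lambda'}(\rho).
\end{equation}
States on $\Lambda$ and $\Lambda'$ that are pinned to the same vectors at all common sites
can be \emph{joined} to a product state. For this state \eqref{eq:super} is an equality.

For $s=\pm$, let $F^s(\Lambda)$ be the minimum of $\cF_\Lambda$ over the states pinned to
$\Omega^s$ at all sites that $\Lambda$ shares with other blocks. By joining states, and by
Theorem~\ref{thm:box}(b),
\begin{equation}\label{eq:sub}
F^s(\Lambda\cup\Lambda')\le F^s(\Lambda)+F^s(\Lambda'),\qquad
F^s(\Lambda)\le S^2|\Lambda| .
\end{equation}

To \emph{measure a block} means to apply the coherent state measurement of
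Appendix~\ref{app} at each of its grid sites. We skip sites that have already been
measured or are fixed by a boundary condition. Afterwards the state is pinned at all grid
sites of the block.

\begin{lem}[Cost of localization]\label{lem:meas}
In any state, measuring one block increases the expectation of $\cF_\Lambda$ by at most
$t^{-2}S^2$.
\end{lem}

\begin{proof}
There are at most $C\ell^2/r\le Ct^{-3}S$ grid sites in a block. By Appendix~\ref{app},
each costs at most $CS+2T\log(2S+1)\le CS$.
\end{proof}

Given unit vectors on the grid, we extend them to a configuration $m$ by minimizing $G_K$
in each box, with a measurable choice of minimizer. From now on $m$ denotes this
extension, and we write $G(\Lambda):=G_\Lambda(m)$ and $G^s(\Lambda):=G^s_\Lambda(m)$. If
$\rho$ is pinned to the given vectors at all grid sites of $\Lambda$, then its mean spins
divided by $S$ are an admissible extension. So Theorem~\ref{thm:box}(a) and
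\eqref{eq:par} give
\begin{equation}\label{eq:gain}
\cF_\Lambda(\rho)\ge c\,G(\Lambda)-S^2|\Lambda| .
\end{equation}

A block $B$ is \emph{heavy} if $G(B)>tS^2$. Let $\widetilde B$ be the square of nine
blocks centred at $B$. We call $B$ \emph{bad} if $\widetilde B$ contains a heavy block,
and \emph{good} otherwise.

\begin{lem}[Order on the scale $\ell$]\label{lem:sign}
Each good block $B$ has a unique sign $s$ such that $G^s(\widetilde B)\le C_0t^2S^2$, where
$C_0$ depends only on $g$. Good blocks that touch have the same sign.
\end{lem}

\begin{proof}
Write $\sigma_P$ for $\sigma_P(m)$ and let $\varphi_P$ be its truncation to
$[-\frac12,\frac12]$. If $P$ and $P'$ share a side, then
$|\sigma_P-\sigma_{P'}|^2\le C(D_P+D_{P'})$. If also $\varphi_P\ne\varphi_{P'}$, then
either $|\sigma_P-\sigma_{P'}|\ge1$, or one of $|\sigma_P|,|\sigma_{P'}|$ is less than
$\frac12$. In both cases
\[
|\varphi_P-\varphi_{P'}|\le
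\sqrt S\,|\sigma_P-\sigma_{P'}|^2+2S^{-1/2}(2-|\sigma_P|-|\sigma_{P'}|)
\le CS^{-3/2}(G_P+G_{P'}).
\]
This is the Modica--Mortola estimate. It shows that the total variation of $\varphi$ on
$\widetilde B$ is at most $Ct\sqrt S$. On a square, the Sobolev--Poincar\'e inequality
bounds the $L^2$ distance of a function from its mean $\bar\varphi$ by a universal
constant times its total variation. Hence
$\sum_{P\subset\widetilde B}|\varphi_P-\bar\varphi|^2\le Ct^2S$.

Choose $s$ with $s\bar\varphi\ge0$. At most $Ct^2S$ plaquettes have
$s\sigma_P\le-\frac12$, and the others satisfy $1-s\sigma_P\le3(1-|\sigma_P|)$. This proves
the bound on $G^s(\widetilde B)$. The remaining claims hold for large $t$, because every
block $B'$ has $G^+(B')+G^-(B')\ge2S\ell^2\ge2t^4S^2$.
\end{proof}

We also need to cut a state along a line of blocks and attach the boundary condition
$\Omega^s$.

\begin{lem}[Cutting]\label{lem:cut}
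Let $\Lambda$ and $\Gamma$ be disjoint sets of blocks, with $\Lambda$ finite, in the plane
or on a torus. Let $\Lambda'$ consist of the blocks of $\Lambda$ that touch $\Gamma$. Let
$\rho$ be a state on $\Lambda$, pinned at all grid sites of $\Lambda'$, and let $s=\pm$.
Then there is a state $\rho'$, pinned to $\Omega^s$ at all sites shared with $\Gamma$,
such that
\begin{equation}\label{eq:cut}
\cF_\Lambda(\rho')\le\cF_\Lambda(\rho)
+C\sum_{B\in\Lambda'}\Big(\sqrt t\,S^2+t^{-1/2}G(B)+t^{-2}G^s(B)\Big).
\end{equation}
The states $\rho$ and $\rho'$ have the same restriction to $\Lambda\setminus\Lambda'$. If
$\rho$ is pinned to $\Omega^s$ on a side of a box, then so is $\rho'$.
\end{lem}

For a good block of sign $s$ the cost in \eqref{eq:cut} is at most $C\sqrt t\,S^2$. This
is much less than the energy $ctS^2$ of a heavy block.

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
By reflection we may take $s=+$. Put $u_x:=(-1)^{x_2}m_x$, so that $\Omega^+$ corresponds
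to $u=e$. For any vector field $u$ let
\[
W_P(u):=S^2\sum_{\text{diagonals }xy\text{ of }P}|u_x-u_y|^2
+\frac S8\sum_{\text{sides }xy\text{ of }P}|u_x-u_y|^2 .
\]
Since $4\sigma_P(m)$ is the sum of $u_x\cdot u_y$ over the sides of $P$, we have
$W_P(u)\le G_P^+(m)$, with equality for unit vectors.

We interpolate in two steps. In a narrow strip we align the odd sublattice with the even
one, and in a wide strip we turn both towards $e$. Put $v_x:=u_x$ for even $x$. For odd
$x$ put $v_x:=u_{x+(0,1)}$ if $x$ lies on a vertical grid line, and $v_x:=u_{x+(1,0)}$
otherwise. The corners of boxes are even. So the values of $v$ on a box, or on a side of a
box, are values of $u$ on the same box or side. Therefore
\begin{equation}\label{eq:v}
\sum_{P\subset K}\sum_{x,y\in P}|v_x-v_y|^2\le CD_K(m),\qquad
S\sum_{x\in K}|u_x-v_x|^2\le CG_K^+(m).
\end{equation}

Let $d$ be the distance to $\Gamma$ in the maximum norm, and put $w:=\ell/\sqrt t$. As in
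De Giorgi's averaging argument, we choose the position $a$ of the cut uniformly at random
in $[\ell/3,2\ell/3]$. Define
\[
\chi_1:=\min\{1,(d-a)_+/\sqrt S\},\qquad \chi_2:=\min\{1,(d-a+w)_+/w\},
\]
\[
\tilde u:=u^{(1)}+u^{(2)},\qquad u^{(1)}:=\chi_1(u-v),\qquad
u^{(2)}:=\chi_2v+(1-\chi_2)e .
\]
Since $\chi_2=1$ wherever $\chi_1>0$, we have $|\tilde u|\le1$. Also $\tilde u=e$ where
$d\le a-w$, and $\tilde u=u$ where $d\ge a+\sqrt S$. Call a box of $\Lambda$
\emph{changed} if it contains a site with $d<a+\sqrt S$. All changed boxes lie in
$\Lambda'$. By \eqref{eq:v},
\[
W_K(u^{(1)})\le CG_K^+(m),\qquad W_K(u^{(2)})\le CS^2\big(D_K(m)+r^2w^{-2}\big).
\]
The probability that a given box is changed and has $W_K(u^{(1)})\ne0$ is at most
$C(\sqrt S+r)/\ell\le Ct^{-2}$. For $u^{(2)}$ the corresponding probability is at most
$C(w+\sqrt S+r)/\ell\le Ct^{-1/2}$. Hence, for some $a$,
\begin{equation}\label{eq:W}
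\sum_{K\text{ changed}}W_K(\tilde u)\le
C\sum_{B\in\Lambda'}\Big(t^{-2}G^+(B)+t^{-1/2}\big(G(B)+tS^2\big)\Big).
\end{equation}

To get unit vectors we use the projection argument of \cite{HL}. For $|z|\le\frac12$ and
$y\neq z$ in the closed unit ball, let $\Pi_zy$ be the point where the ray from $z$
through $y$ meets the unit sphere. Then $\Pi_z$ fixes the sphere, and
$|\Pi_zy-\Pi_zy'|\le C|y-y'|/|y-z|$. Since $|y-z|^{-2}$ is locally integrable in
$\mathbb R^3$, averaging over $z$ shows that \eqref{eq:W} also holds, with a larger $C$,
for some $u':=\Pi_z\tilde u$.

In each changed box we now take the state given by Theorem~\ref{thm:box}(b) for the
configuration $(-1)^{x_2}u'_x$. On the union of the other boxes we keep the restriction of
$\rho$. These states are pinned to the same vectors at common sites, so they can be
joined. The result $\rho'$ has the required boundary values. By Theorem~\ref{thm:box}, the
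energy of a changed box has increased by at most $CW_K(u')+2S$. The entropy has decreased
by at most $\ell^2|\Lambda'|\log(2S+1)$. With \eqref{eq:par} and \eqref{eq:W} this gives
\eqref{eq:cut}.
\end{proof}

\section{Order in the thermodynamic limit}\label{sec:order}

We treat two settings together. In the \emph{square}, $\Lambda_R$ is the set of blocks in
$[0,R\ell]^2$, with $R\ge1$, and $\rho$ is a minimizer for $F^+(\Lambda_R)$. We put
$m=\Omega^+$ on the boundary of the square and outside it. On the \emph{torus} of side
$R\ell$, with $R\ge100$, $\rho$ is any minimizer of $\cF$. In both settings $\E$ denotes
expectation over the outcomes of measurements in the state $\rho$.

A \emph{contour} is a connected component of the set of bad blocks. Let $\gamma(b)$ be the
contour containing the block $b$, with $\gamma(b)=\emptyset$ if $b$ is good. At least one
ninth of the blocks of a contour are heavy, so
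\begin{equation}\label{eq:peierls}
G(\gamma)\ge\tfrac19\,tS^2|\gamma| .
\end{equation}

\begin{thm}\label{thm:contour}
Assume \eqref{eq:par}, with $t$ and then $S$ sufficiently large. In both settings, for all
$R$ and all blocks $b$,
\begin{equation}\label{eq:contour}
\E\,G(\gamma(b))\le S^2/t .
\end{equation}
\end{thm}

We first record some geometry and deduce Theorem~\ref{thm:main}.

If a set $V$ of blocks in the plane and its complement are both connected, then
$\partial V$ is connected. Indeed, two closed connected sets that cover the plane have
connected intersection, and $\partial V$ consists of the blocks of $V$ that meet this
intersection. This applies to each component $V$ of the complement of a contour $\gamma$.
The blocks of $\partial V$ are good, so by Lemma~\ref{lem:sign} they have a common sign.

The \emph{hull} of $\gamma$ is the union of $\gamma$ and the bounded components of its
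complement. It has at most $|\gamma|^2$ blocks. Two blocks that lie in no hull have the
same sign. To see this, join them by a path, and reroute it along the exterior boundary of
each contour that it meets. In the square this common sign is $+$. On the torus we call a
contour \emph{small} if $|\gamma|\le R/10$. A small contour lifts to the plane together
with its neighbourhood. So the statements about one contour hold for small contours, and
the common sign exists if all contours are small.

Suppose that \eqref{eq:contour} holds for some $R$. By \eqref{eq:peierls}, the quantity
$Z:=R^{-2}\sum_\gamma|\gamma|^2$ satisfies
\begin{equation}\label{eq:Z}
\E Z=R^{-2}\sum_b\E|\gamma(b)|\le Ct^{-2}.
\end{equation}
At most $ZR^2$ blocks lie in hulls. We always have $G(B)\le tS^2+G(\gamma(B))$ and
$G^+(B)\le G(B)+2S\ell^2$. In the square it follows, with Lemma~\ref{lem:sign}, that
\begin{equation}\label{eq:mean}
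R^{-2}\sum_{B\in\Lambda_R}\E\,G(B)\le2tS^2,\qquad
R^{-2}\sum_{B\in\Lambda_R}\E\,G^+(B)\le Ct^2S^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main} using Theorem~\ref{thm:contour}]
Let $L=R\ell$ and $\hat\sigma:=L^{-2}\sum_P\sigma_P$, and define $\hat\sigma(m)$ likewise.
In the square, \eqref{eq:mean} gives $\E\,\hat\sigma(m)\ge1-Ct^{-2}$. On the torus, if
$Z\le1/100$ then all contours are small, and Lemma~\ref{lem:sign} gives
$|\hat\sigma(m)|\ge1-2Z-Ct^{-2}$. So there $\E|\hat\sigma(m)|\ge1-Ct^{-2}$, by
\eqref{eq:Z}.

To return to the quantum observable, measure the sites off the grid as well, and call the
resulting configuration $\Omega$. It agrees with $m$ on the grid. By \eqref{eq:sub} and
\eqref{eq:par} we have $\sum_P\rho(h_P)\le CSL^2$. Hence \eqref{eq:symbol} gives
$\sum_P\E D_P(\Omega)\le CL^2/S$. The minimality of $m$ implies
$D_K(m)\le D_K(\Omega)+r^2/S$. Applying \eqref{eq:rigid} to both $m$ and $\Omega$, we find
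\[
\E|\hat\sigma(\Omega)-\hat\sigma(m)|\le C_rS^{-1/2}.
\]
By Appendix~\ref{app},
\[
\rho(\hat\sigma)\ge\E\,\hat\sigma(\Omega)-CS^{-1},\qquad
\rho(\hat\sigma^2)\ge\E\,\hat\sigma(\Omega)^2-CS^{-1}-CL^{-2},
\]
where the last term accounts for pairs of overlapping plaquettes. Take $t$ and then $S$
large. On the torus we obtain \eqref{eq:lro}. In the square we obtain
$\rho(\hat\sigma)\ge1-\epsilon$.

Using $\rho$ and its reflection as trial states and letting $R\to\infty$ proves
\eqref{eq:kink}. For $\lambda>0$, every equilibrium state of $H-\lambda\sum_P\sigma_P$ then
gives $\sigma_P$ an expectation of at least
$(f(T,0)-f(T,\lambda))/\lambda\ge1-\epsilon$. The free energy density is affine and lower
semicontinuous, so a limit point as $\lambda\downarrow0$ is an equilibrium state of $H$.
We average it over $SU(2)$ to get $\omega^+$, and reflect to get $\omega^-$.
\end{proof}

To remove a contour we may have to change the sign in its interior. The reflection cannot
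be used for this directly, since it changes the shape of the interior. We use the
following lemma instead.

\begin{lem}[Change of boundary condition]\label{lem:flip}
Suppose that \eqref{eq:contour} holds in the square $\Lambda_R$. Let $V$ be a connected
set of blocks whose smallest enclosing square has a side of $R$ blocks. Then
\begin{equation}
|F^+(V)-F^-(V)|\le C\sqrt t\,S^2|\partial V| .
\end{equation}
\end{lem}

\begin{proof}
By reflection, $F^+(\Lambda_R)=F^-(\Lambda_R)=:R^2f_R$. We claim that for every finite set
$\Lambda$ of blocks and both signs,
\begin{equation}\label{eq:upper}
F^s(\Lambda)\le f_R|\Lambda|+C\sqrt t\,S^2|\partial\Lambda| .
\end{equation}
It suffices to take $s=+$. Tile the plane by translates of $\Lambda_R$, each carrying a
copy of $\rho$, and shift the tiling by a uniformly random number of blocks in each
direction. Let $\rho_1$ be the restriction of this state to $\Lambda$.

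Order the blocks of $\Lambda_R$. Let $\varsigma(B)$ be the conditional entropy, in $\rho$,
of the sites assigned to $B$ given those assigned to all earlier blocks. These numbers add
up to $\cS_{\Lambda_R}(\rho)$. Extend $\varsigma$ to the shifted tiling. Strong
subadditivity \cite{LR} gives $\cS_\Lambda(\rho_1)\ge\sum_{B\in\Lambda}\varsigma(B)$. The
energy is also a sum over blocks. So the average of $\cF_\Lambda(\rho_1)$ over the shift
is at most $f_R|\Lambda|$.

Now measure the blocks of $\partial\Lambda$, skipping the sites on the boundaries of the
tiles. Then apply Lemma~\ref{lem:cut}, with $\Gamma$ the complement of $\Lambda$. Each
block of $\partial\Lambda$ has a uniformly distributed position in its tile. By
Lemma~\ref{lem:meas} and \eqref{eq:mean}, the expected cost is therefore at most
$C\sqrt t\,S^2$ per block. This proves \eqref{eq:upper}.

Translate $V$ into $\Lambda_R$. By \eqref{eq:sub} and \eqref{eq:upper},
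\[
R^2f_R\le F^s(V)+F^s(\Lambda_R\setminus V)
\le F^s(V)+f_R(R^2-|V|)+C\sqrt t\,S^2(|\partial V|+R).
\]
Since $V$ meets $R$ rows or $R$ columns, $|\partial V|\ge R$. Combined with
\eqref{eq:upper} for $V$, this shows that both $F^+(V)$ and $F^-(V)$ are within
$C\sqrt t\,S^2|\partial V|$ of $f_R|V|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contour}]
We begin with the square and argue by induction on $R$. Assume \eqref{eq:contour} for all
smaller squares. For $R=1$ this assumption is empty.

We explore $\gamma=\gamma(b)$ step by step. First measure $\widetilde b$, and stop if $b$
is good. Otherwise continue by measuring $\widetilde B$ for each block $B$ touching the
part of $\gamma$ found so far. Blocks outside $\Lambda_R$ need no measurement. In total at
most $9+25|\gamma|$ blocks are measured, and the outcomes have the same law as when the
whole grid is measured. Let $\rho'$ be the final state. Applying Lemma~\ref{lem:meas} at
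each step, conditionally on the earlier outcomes, gives
\begin{equation}\label{eq:cost}
\E\,\cF_{\Lambda_R}(\rho')\le F^+(\Lambda_R)+t^{-2}S^2\big(9+25\,\E|\gamma|\big).
\end{equation}
We will show that for every outcome
\begin{equation}\label{eq:erase}
\cF_{\Lambda_R}(\rho')\ge F^+(\Lambda_R)+c\,G(\gamma)-C\sqrt t\,S^2|\gamma| .
\end{equation}
This is clear if $\gamma=\emptyset$, since $\rho'$ satisfies the boundary condition.

Suppose $\gamma\neq\emptyset$. Let $V_1,\dots,V_k$ be the bounded components of its
complement, and let $s_i$ be the sign on $\partial V_i$. Let $V_0$ be the part of the
unbounded component that lies in $\Lambda_R$, and let $s$ be the sign on the exterior
boundary of $\gamma$.

A rightmost block of $V_i$, $i\ge1$, is good, and its right neighbour is bad. So there is
a heavy block two columns to its right. The same holds in the other three directions, and
all heavy blocks lie in $\Lambda_R$. Thus $V_i\subset\Lambda_R$, and $V_i$ fits in a
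square smaller than $\Lambda_R$. By the induction hypothesis, Lemma~\ref{lem:flip}
applies. Together with Lemma~\ref{lem:cut} it gives
\begin{equation}\label{eq:inner}
F^s(V_i)\le F^{s_i}(V_i)+C\sqrt t\,S^2|\partial V_i|
\le\cF_{V_i}(\rho')+C\sqrt t\,S^2|\partial V_i| .
\end{equation}

We now build a trial state on $\Lambda_R$. On $V_0$ we use the state obtained from $\rho'$
by Lemma~\ref{lem:cut}, with $\Gamma=\gamma$ and sign $s$. On $\gamma\cap\Lambda_R$ and on
each $V_i$, $i\geq1$, we use a minimizer for $F^s$. These states can be joined.

The result satisfies the boundary condition on $\Lambda_R$. For $s=+$ this follows from
the last statement of Lemma~\ref{lem:cut}. For $s=-$, note that a good block that lies
outside $\Lambda_R$, or touches a block outside, has sign $+$. So neither $\gamma$ nor its
exterior boundary reaches the boundary of the square, and nothing is changed there.

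At most $8|\gamma|$ blocks outside $\gamma$ touch it. From \eqref{eq:sub},
\eqref{eq:cut} and \eqref{eq:inner} we therefore get
\[
F^+(\Lambda_R)\le\sum_{i=0}^k\cF_{V_i}(\rho')+C\sqrt t\,S^2|\gamma| .
\]
On the other hand, \eqref{eq:super} and \eqref{eq:gain} give
\[
\cF_{\Lambda_R}(\rho')\ge\sum_{i=0}^k\cF_{V_i}(\rho')+c\,G(\gamma)-S^2|\gamma| .
\]
This proves \eqref{eq:erase}. Combining it with \eqref{eq:cost} and \eqref{eq:peierls}, we
find
\begin{equation}\label{eq:close}
\big(c-Ct^{-1/2}\big)\,\E\,G(\gamma)\le9t^{-2}S^2 .
\end{equation}
The constants do not depend on $R$, since the induction hypothesis \eqref{eq:contour}
contains no unspecified constant. For large $t$, \eqref{eq:close} implies
\eqref{eq:contour}. This completes the induction. In particular, Lemma~\ref{lem:flip} holds
for every finite connected set of blocks in the plane.

On the torus we explore $\gamma=\gamma(b)$ in the same way. If $\gamma$ is empty or small,
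put $\Gamma:=\gamma$. The proof of \eqref{eq:erase} then applies, with $V_0$ the complement
of the hull and with $\min\cF$ in place of $F^+(\Lambda_R)$.

If $\gamma$ is not small, we also explore all contours that meet or touch the row or the
column of blocks through $b$. Let $\Gamma$ be the union of this row, this column and these
contours. The row and column contain at most $2R\le20|\gamma|$ blocks, so
$G(\Gamma)\ge ctS^2|\Gamma|$ by \eqref{eq:peierls}. At most $25|\Gamma|$ blocks have been
measured. Each component $V_i$ of the complement of $\Gamma$ lies in a planar square of
side $R-1$. Its complement in the plane is connected, since every part of $\Gamma$ is
connected to the frame of that square. The blocks of $\partial V_i$ are good, so they have
a common sign, and \eqref{eq:inner} holds with $s=+$. We join minimizers for $F^+(\Gamma)$
and for the $F^+(V_i)$ to a trial state. This gives \eqref{eq:erase} for the torus, with
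$\Gamma$ in place of $\gamma$.

In all cases, then, \eqref{eq:cost} and \eqref{eq:erase} hold on the torus with $\Gamma$ in
place of $\gamma$. Hence so does \eqref{eq:close}. Since $\gamma\subset\Gamma$, this proves
Theorem~\ref{thm:contour}.
\end{proof}

\appendix
\section{Facts about coherent states}\label{app}

For a unit vector $\Omega$, the coherent state $|\Omega\rangle$ is the normalized
eigenvector of $\Omega\cdot\bS$ with eigenvalue $S$. It satisfies
$\langle\Omega|\bS|\Omega\rangle=S\Omega$. With $d\mu=(2S+1)\,d\Omega/4\pi$ one has
\cite{L}
\begin{equation}\label{eq:res}
\int|\Omega\rangle\langle\Omega|\,d\mu=1,\qquad
(S+1)\int\Omega\,|\Omega\rangle\langle\Omega|\,d\mu=\bS .
\end{equation}
Let $\pi_\Omega$ be the projection onto $|\Omega\rangle$ at the site $x$. Measuring $x$ in
a state with density matrix $\rho$ gives the outcome $\Omega$ with probability
$\tr(\pi_\Omega\rho)\,d\mu$. The new state is
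$\rho'=\pi_\Omega\rho\,\pi_\Omega/\tr(\pi_\Omega\rho)$. Measurements at different sites
commute. So if sites are chosen according to earlier outcomes, the law is the same as if
all sites were measured first and the outcomes then revealed in that order.

By \eqref{eq:res}, measuring $x$ gives
$\E\,\rho'(\bS_x\cdot\bS_y)=\frac S{S+1}\rho(\bS_x\cdot\bS_y)$ for $y\ne x$. Expectations
of observables away from $x$ are unchanged on average. Since
$\|\bS_x\cdot\bS_y\|=S(S+1)$, the expected energy changes by at most $CS$.

Suppose that each site is either measured with outcome $\Omega_x$ or pinned to $\Omega_x$
from the start. Then \eqref{eq:res} gives, for $x\neq y$,
\begin{equation}\label{eq:symbol}
\big|S^{-2}\rho(\bS_x\cdot\bS_y)-\E\,\Omega_x\cdot\Omega_y\big|\le CS^{-1}.
\end{equation}
The corresponding estimate holds for a product of two such bonds on four different sites.

Finally, let $A$ be a set of sites not containing $x$. Mutual information does not
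increase under a measurement, by strong subadditivity \cite{LR}. This says that
\[
\E\,\cS(\rho'_A)\ge\cS(\rho_{A\cup\{x\}})-\cS(\rho_x).
\]
Also $|\cS(\rho_{A\cup\{x\}})-\cS(\rho_A)|\le\cS(\rho_x)\le\log(2S+1)$, and $\rho'_x$ is
pure. So one measurement lowers the expected entropy of any set of sites by at most
$2\log(2S+1)$.

\end{document}
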